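\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\J}{\mathcal J}
\newcommand{\K}{\mathcal K}
\newcommand{\Nc}{\mathcal N}
\newcommand{\ph}{\varphi}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Rot}{\operatorname{Rot}}

\title{A Killip--Simon theorem for Hill's equation\\ with infinitely many gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
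The Killip--Simon theorem characterizes square integrable potentials on the half-line by a Lieb--Thirring sum and a logarithmic integral. We extend it to periodic backgrounds whose gap lengths satisfy $\sum j\ga_j<\infty$. This covers every $C^2$ periodic potential, with any pattern of open and closed gaps. We show that the spectral conditions hold exactly when the potential is $L^2$-close to a moving point of the isospectral torus whose angles drift, up to a square summable error, at a rate set by the local mean of the perturbation. The drift is a feature of infinitely many gaps: the condition known from periodic Jacobi matrices, square summability of the distance to the torus, is always necessary, and it is sufficient if and only if finitely many gaps are open. For monotone perturbations we obtain an explicit criterion.
\end{abstract}

\section{Introduction}

\subsection{The Killip--Simon theorem and periodic backgrounds}

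Throughout, $V\in L^2_{\rm loc}([0,\infty))$ is real and in the limit point case at infinity, and $H_V=-d^2/dx^2+V$ has a Dirichlet condition at $0$. If $\psi(\cdot,z)$ solves $-\psi''+V\psi=z\psi$ and is square integrable at $+\infty$, the Weyl function is $m(z)=\psi'(0,z)/\psi(0,z)$. It carries the same information as the spectral measure. For real $\la$ we write $m(\la)=m(\la+i0)$.

Killip and Simon \cite[Theorem 1.3]{KS09} proved that $V\in L^2(0,\infty)$ if and only if the negative spectrum is discrete, the negative eigenvalues satisfy $\sum|\la|^{3/2}<\infty$, and
\begin{equation}\label{KS}
\int_0^\infty\log\Big(1+\frac{|m(\la)-i\sqrt\la|^2}{4\sqrt\la\,\im m(\la)}\Big)\sqrt\la\,d\la<\infty .
\end{equation}
(They also give a spectral condition that guarantees $V\in L^2_{\rm loc}$, which we take as a standing assumption.) This is the continuum version of their theorem on Jacobi matrices \cite{KS03}. Its proof rests on the Zakharov--Faddeev sum rule \cite{ZF}, whose relevance to $L^2$ potentials was discovered by Deift and Killip \cite{DK}.

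For a periodic background, the free operator must be replaced by a whole torus of isospectral operators. Damanik, Killip and Simon \cite[Theorem 1.4]{DKS} treated periodic Jacobi matrices with all gaps open. There the spectral conditions are equivalent to square summability of the local distances to the torus. Yuditskii \cite{Yu} removed the restriction on the gaps and treated every finite union of intervals.

The corresponding problem for periodic Schr\"odinger operators, that is, for Hill's equation, has to our knowledge remained open. The paper \cite{DKS} contains a Schr\"odinger form of its key operator identity, but no continuum theorem of this type. It is known that $L^2$ perturbations preserve the absolutely continuous spectrum \cite{Ki}, and there are eigenvalue bounds in an individual gap \cite{HS,FS}. A characterization must control infinitely many shrinking gaps at once, on a torus of infinite dimension.

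\subsection{The results in brief and the plan of the paper}

We give such a characterization. The spectral side has the expected form. The potential side contains a new term, whose origin is simple. A slowly varying perturbation $w$ shifts all gaps by $w$ at the same time, so it is felt by every gap. With infinitely many gaps the resulting costs need not be summable, even when $w\in L^2$. They vanish if the phase of the background is modulated so that each gap stays in place, and the correct condition measures the deviation from this modulation.

The proof has two parts. First we attach to $V$ a path on the isospectral torus and prove an exact sum rule for the $L^2$ distance between $V$ and that path. Three ideas here are borrowed. The step-by-step method, combined with semicontinuity, comes from \cite{KS03,KS09}. Gluing a half-line operator to an element of the torus, and using one auxiliary energy in each gap, come from \cite{Yu}. Second, we show that this particular path is as good as any other, after averaging over the auxiliary energies. This requires estimates that are uniform over all gaps.

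Section \ref{sres} states the results without the auxiliary objects. Section \ref{ssum} gives the sum rule and deduces the main theorem. The sum rule and the corollaries are proved in Section \ref{sproof}. The estimates on the torus and the averaging argument are in two appendices.

\subsection{Hill's equation and its isospectral torus}\label{shill}

Let $V_0\in L^2_{\rm loc}(\R)$ be real and $1$-periodic. After adding a constant, its spectrum on the line is
\[
E=[0,\infty)\setminus\bigcup_{j\in\J}(a_j,b_j),\qquad a_j,b_j=\pi^2j^2+O(1),
\]
where $\J\subset\{1,2,\dots\}$ labels the open gaps. All sums and products over gaps run over $\J$. Put $\ga_j=b_j-a_j$ and $o_j=(a_j+b_j)/2$. We assume
\begin{equation}\label{A}
\sum_j j\,\ga_j<\infty .
\end{equation}
This holds for $V_0\in C^2$, since then $(j^2\ga_j)\in\ell^2$. Implicit constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $E$, unless we say otherwise.

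We use the following classical facts; see \cite{Ma,Tr,GT,Ko,PT}. The $1$-periodic potentials with spectrum $E$ are parametrized bijectively by the torus $\T=(\R/2\pi\Z)^\J$. The potential $U_\ph$ attached to $\ph\in\T$ has Dirichlet eigenvalues $\mu_j=o_j-\frac12\ga_j\cos\ph_j$ on $(0,1)$, and the sign of $\sin\ph_j$ records the sheet of $\mu_j$. We write $V_0=U_{\ph^\circ}$. Let $k=\sqrt z$ with $\im k>0$, let $s_j(z)=\sqrt{(z-a_j)(z-b_j)}\sim z$, and set
\[
R=k\prod_j\frac{s_j(z)}{z-\mu_j},\qquad r_j(z)=k\prod_{i\ne j}\frac{s_i(z)}{z-\mu_i},\qquad
q=\sum_j\frac{\ga_j\sin\ph_j}{2}\,\frac{r_j(\mu_j)}{\mu_j-z}.
\]
Then $U_\ph(x)=U(\ph(x))$, where $\ph(0)=\ph$ and
\begin{equation}\label{dub}
U(\ph)=\sum_j\ga_j\cos\ph_j,\qquad \ph_j'=\Omega_j(\ph):=2r_j(\mu_j).
\end{equation}
These are the trace formula and the Dubrovin flow. The flow has period $1$. The solutions for $U_\ph$ that are square integrable at $\pm\infty$ have logarithmic derivatives
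\begin{equation}\label{mpm}
m^\pm_\ph(z)=q\pm iR
\end{equation}
at $x=0$. Thus $\pm\im m^\pm_\ph>0$ on the upper half-plane $\C_+$, and $m_\ph^-=\overline{m^+_\ph}$ on $E$.

All $U_\ph$ have the same mean. The gradient of $\mu_j$ with respect to the potential is $2\sin^2(\pi jx)+O(1/j)$, uniformly on bounded sets of $L^2(0,1)$. Hence
\begin{equation}\label{mulip}
\sum_j\ga_j^2(\cos\ph_j-\cos\tilde\ph_j)^2\lesssim\|U_\ph-U_{\tilde\ph}\|^2 ,
\end{equation}
where $\|\cdot\|$ is the norm of $L^2(0,1)$. Finally, the product formula for the discriminant $\Delta$, together with $\Delta^2-4=4\sinh^2\Lambda$, shows that the Lyapunov exponent satisfies
\begin{equation}\label{lyap}
\Lambda(\la)\asymp \ga_j/j\qquad\text{for }|\la-o_j|\le\ga_j/4 .
\end{equation}

\section{Spectral measures near the isospectral torus}\label{sres}

\subsection{The main theorem}

For $\la\in E$ put
\[
\K(\la)=\log\Big(1+\frac{|m(\la)-m^+_{\ph^\circ}(\la)|^2}{4\im m(\la)\,\im m^+_{\ph^\circ}(\la)}\Big),\qquad
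\omega(\la)=\sqrt\la\,\min\Big(1,\ \inf_j\frac{\dist(\la,[a_j,b_j])}{\ga_j}\Big)^{1/2},
\]
with $\K=\infty$ where $\im m=0$. Let $|t|_{a}$ denote the distance from $t$ to $a\Z$.

\begin{thm}\label{main}
Assume \eqref{A}. The following statements are equivalent.
\begin{itemize}
\item[{\rm(S)}] The spectrum of $H_V$ outside $E$ is discrete, its eigenvalues satisfy
\begin{equation}\label{LT}
\sum_{\la<0}|\la|^{3/2}+\sum_j\frac{j}{\sqrt{\ga_j}}\sum_{\la\in(a_j,b_j)}\dist(\la,E)^{3/2}<\infty,
\end{equation}
and $\int_E\K(\la)\,\omega(\la)\,d\la<\infty$.
\item[{\rm(P)}] There are points $\ph^0,\ph^1,\ldots\in\T$ such that the functions $v_n=V(n+\cdot)-U_{\ph^n}$ and their means $\bar v_n=\int_0^1v_n$ satisfy
\begin{equation}\label{P}
\sum_{n\ge0}\Big(\|v_n\|^2+\sum_j j^2\Big|\ph_j^{n+1}-\ph_j^n+\frac{\bar v_n}{\pi j}\Big|_{2\pi}^2\Big)<\infty .
\end{equation}
\end{itemize}
\end{thm}

For $V_0=0$ the torus is a point, (P) says that $V\in L^2$, and we recover \eqref{KS}.

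\begin{rem}\rm
Assumption \eqref{A} cannot be weakened. If all $\ph_j=\pi/2$, then $V=U_\ph$ satisfies (P) and $H_V$ has an eigenvalue at every $o_j$. For this $V$, condition \eqref{LT} is the same as \eqref{A}.
\end{rem}

\subsection{The distance to the torus}

The literal counterpart of the condition in \cite{DKS} is
\begin{equation}\label{D}
\sum_{n\ge0}\ \inf_{\ph\in\T}\int_0^2|V(n+x)-U_\ph(x)|^2\,dx<\infty .
\end{equation}

\begin{cor}\label{cor1}
Assume \eqref{A}. Then {\rm(S)} implies \eqref{D}. The converse holds for all $V$ if and only if $\J$ is finite.
\end{cor}

\subsection{Monotone perturbations}

\begin{cor}\label{cor2}
Assume \eqref{A}, and let $w\in L^2(0,\infty)$ be nonnegative and nonincreasing. Then $V=V_0+w$ satisfies {\rm(S)} if and only if
\begin{equation}\label{orl}
\sum_j\int_0^\infty\min(w(x),\ga_j)^2\,dx<\infty .
\end{equation}
\end{cor}

For a Mathieu potential, $\ga_j\asymp C^j/((j-1)!)^2$ \cite{AS}. Then \eqref{orl} says that
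\[
\int^\infty w^2\,\frac{\log(1/w)}{\log\log(1/w)}\,dx<\infty .
\]
So a square integrable perturbation that equals $x^{-1/2}/\log x$ for large $x$ violates (S).

These results concern the weights in (S), which are the ones produced by the sum rule below. We make no claim about describing the class \eqref{D} by spectral conditions of another form when $\J$ is infinite.

\section{The sum rule}\label{ssum}

\subsection{A path on the torus}

Choose one energy $c_j$ in each interval $I_j=[o_j-\varepsilon_0\ga_j,\,o_j+\varepsilon_0\ga_j]$. The constant $\varepsilon_0\in(0,1/8)$ is fixed in Appendix 2. We write $\lesssim_c$ when a constant may depend on $c=(c_j)$. Define angles $\Theta_j^\pm(\ph)\in\R/\pi\Z$ by
\[
m_\ph^\pm(c_j)=\pi j\cot\Theta^\pm_j(\ph).
\]
On $\T$ we use the distances
\[
d_2(\ph,\tilde\ph)^2=\sum_j\ga_j^2|\ph_j-\tilde\ph_j|_{2\pi}^2,\qquad d_\infty(\ph,\tilde\ph)=\sup_j|\ph_j-\tilde\ph_j|_{2\pi}.
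\]
We use the same symbols on $(\R/\pi\Z)^\J$, with $|\cdot|_\pi$ in place of $|\cdot|_{2\pi}$. The next two lemmas are proved in Appendix 1.

\begin{lem}\label{coord}
\begin{itemize}
\item[{\rm(a)}] The $\Theta_j^\pm$ lift to continuous real functions on $\R^\J$, and
\[
\Theta_j^\pm(\ph)-\Theta_j^\pm(\tilde\ph)=\tfrac12(\ph_j-\tilde\ph_j)+O\big(j^{-2}\sup_i|\ph_i-\tilde\ph_i|\big).
\]
Moreover $|\sin(\Theta_j^+-\Theta_j^-)|\gtrsim1$ and $|\partial\Theta_j^\pm/\partial c_j|\lesssim1/\ga_j$.
\item[{\rm(b)}] The map $\Theta^-:\T\to(\R/\pi\Z)^\J$ is a homeomorphism, and for $p=2,\infty$,
\[
d_p(\ph,\tilde\ph)\lesssim_c d_p(\Theta^-(\ph),\Theta^-(\tilde\ph)).
\]
\item[{\rm(c)}] $\|U_\ph-U_{\tilde\ph}\|\lesssim d_2(\ph,\tilde\ph)$.
\end{itemize}
\end{lem}

Let $H$ be the operator on $\R$ with potential $V_0$ on $(-\infty,0)$ and $V$ on $(0,\infty)$. Let $u_j$ be its solution at energy $c_j$ that decays at $-\infty$, and define $\theta_j(x)$ by $u_j'/u_j=\pi j\cot\theta_j$. By Lemma \ref{coord}(b) there is a unique path $\phi:[0,\infty)\to\T$ with
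\[
\Theta^-_j(\phi(x))=\theta_j(x)\qquad\text{for all }j .
\]
It starts at $\phi(0)=\ph^\circ$. We call it the \emph{tracking path}, and we put
\[
W(x)=V(x)-U(\phi(x)).
\]

\begin{lem}\label{track}
Each $\phi_j$ is locally absolutely continuous, and $|\phi_j'-\Omega_j(\phi)|\lesssim_c|W|$ almost everywhere. For $n\geq0$ let $v=V(n+\cdot)-U_{\phi(n)}$. Then $\|W(n+\cdot)\|\asymp_c\|v\|$. If $\|v\|\le M$, then
\[
\sum_jj^2\Big|\phi_j(n+1)-\phi_j(n)+\frac{\bar v}{\pi j}\Big|_{2\pi}^2\lesssim_{c,M}\|v\|^2 .
\]
\end{lem}

\subsection{The identity}

Define the weight
\[
h(z)=k\prod_j\frac{s_j(z)}{z-c_j}.
\]
Its boundary values are nonnegative on $E$ and imaginary off $E$. Uniformly in $c$,
\begin{equation}\label{hsize}
h\asymp\omega\ \text{ on }E,\qquad |h|\asymp\sqrt{|\la|}\ \text{ on }(-\infty,0),\qquad
|h|\asymp\frac{j\sqrt{(\la-a_j)(b_j-\la)}}{|\la-c_j|}\ \text{ on }(a_j,b_j).
\end{equation}
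For $\la\in(a_j,b_j)$, let $\Nc(\la)$ be the rank of the spectral projection of $H$ for the open interval between $c_j$ and $\la$. For $\la<0$, use the interval $(-\infty,\la)$. Set
\[
Q=\frac4\pi\int_E\K\,h\,d\la+8\int_{\R\setminus E}\Nc\,|h|\,d\la\ \in[0,\infty].
\]

\begin{thm}\label{sum}
We always have $Q\le\int_0^\infty W^2$. If no $c_j$ is an eigenvalue of $H$, then
\[
Q=\int_0^\infty W(x)^2\,dx ,
\]
where both sides may be infinite.
\end{thm}

The tracking path depends on $c$, and it can be a poor fit to $V$ when $H$ has eigenvalues very close to the $c_j$. The following proposition, proved in Appendix 2, shows that this is exceptional. From now on, $\mathbb E$ refers to independent $c_j$, each uniform on $I_j$.

\begin{prop}\label{aver}
If $(\ph^n)$ satisfies \eqref{P}, then
\[
\mathbb E\sum_{n\ge0}\sum_j\ga_j^2\,|\theta_j(n)-\Theta_j^-(\ph^n)|_\pi^2<\infty .
\]
\end{prop}

\subsection{From the sum rule to Theorem \ref{main}}

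A Dirichlet condition at $0$ changes the resolvent of $H$ by rank one. The left half-line operator has at most one eigenvalue in each gap and none below $0$. So on any interval of $\R\setminus E$, the spectral projections of $H$ and $H_V$ have ranks that differ by at most $2$. By \eqref{A}, the first two conditions in (S) hold for $H_V$ if and only if they hold for $H$.

An eigenvalue $\la\in(a_j,b_j)\setminus\{c_j\}$ of $H$ contributes to $\int\Nc|h|$ the integral $F(\la)$ of $|h|$ between $\la$ and the edge of the gap on the same side of $c_j$. By \eqref{hsize},
\begin{equation}\label{Fsize}
1\lesssim\frac{F(\la)}{j\ga_j^{-1/2}\dist(\la,E)^{3/2}}\lesssim1+\log\frac{\ga_j}{|\la-c_j|}.
\end{equation}
A negative eigenvalue contributes an amount comparable to $|\la|^{3/2}$.

\smallskip\noindent\textbf{(S) implies (P).} The right side of \eqref{Fsize} has bounded expectation, so $\mathbb E\,Q<\infty$. Choose $c$ such that $Q<\infty$ and no $c_j$ is an eigenvalue of $H$. Theorem \ref{sum} gives $W\in L^2$. By Lemma \ref{track}, the points $\ph^n=\phi(n)$ satisfy \eqref{P}.

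\smallskip\noindent\textbf{(P) implies (S).} By Proposition \ref{aver} and Lemma \ref{coord}(b), we can choose $c$ with $\sum_nd_2(\phi(n),\ph^n)^2<\infty$. Lemma \ref{coord}(c) and \eqref{P} give $\sum_n\|V(n+\cdot)-U_{\phi(n)}\|^2<\infty$. So $W\in L^2$ by Lemma \ref{track}, and $Q<\infty$ by Theorem \ref{sum}. Now \eqref{hsize} and \eqref{Fsize} give (S). Eigenvalues at the points $c_j$ add at most $\sum j\ga_j$ to \eqref{LT}. \qed

\section{Proofs}\label{sproof}

\subsection{Local formulas}

Let $N_j$ be the complex $\delta$-neighbourhood of $[a_j,b_j]$. Here $\delta$ is so small that the $2\delta$-neighbourhoods are disjoint and avoid $0$. Write
\[
z=o_j-\tfrac12\ga_j\cos\alpha,\qquad s_j=\tfrac i2\ga_j\sin\alpha .
\]
For $z\in\C_+$ we take $\alpha=\alpha_j(z)$ with $0<\re\alpha<\pi$ and $\im\alpha>0$. Since $z-\mu_j=\frac12\ga_j(\cos\ph_j-\cos\alpha)$, formula \eqref{mpm} becomes
\begin{equation}\label{loc}
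m_\ph^\pm(z)=S_j(z)+r_j(z)\cot\frac{\ph_j\mp\alpha}2 ,
\end{equation}
where
\[
S_j(z)=\frac{\ga_j\sin\ph_j}2\,\frac{r_j(z)-r_j(\mu_j)}{z-\mu_j}+\sum_{l\ne j}\frac{\ga_l\sin\ph_l}{2}\,\frac{r_l(\mu_l)}{\mu_l-z}.
\]
The functions $r_j$ and $S_j$ are analytic in $N_j$ and real on the real axis, where $r_j>0$.

\begin{lem}\label{est}
For $z\in N_j$ we have $|r_j(z)|\asymp j$. Each of the functions $f=r_j(z)-\pi j$, $S_j(z)$, $\Omega_j-2\pi j$ satisfies
\[
|f|\lesssim\frac1j,\qquad\Big|\frac{\partial f}{\partial\ph_i}\Big|\lesssim\frac{\ga_i}{1+|i-j|}.
\]
\end{lem}

\begin{proof}
We work on the $2\delta$-neighbourhood, so that Cauchy's estimates control derivatives in $z$. Splitting the sums at $i=j/2$ and using \eqref{A} gives
\begin{equation}\label{sums}
\sum_i\frac{\ga_i}{1+|i-j|}\lesssim\frac1j,\qquad\sum_{i\ne j}\frac{\ga_i}{|i^2-j^2|}\lesssim\frac1{j^2}.
\end{equation}
For $i\ne j$, the factor $s_i/(z-\mu_i)$ is bounded below and equals $1+O(\ga_i/|i^2-j^2|)$. Also $k=\pi j+O(1/j)$. This proves the bounds on $r_j$, and \eqref{sums} then gives $|S_j|\lesssim1/j$.

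Next, $\partial_ir_j=r_j\,\partial_i\mu_i/(z-\mu_i)=O(\ga_i/|i-j|)$ for $i\neq j$, and $\partial_jr_j=0$. The claims on $\Omega_j=2r_j(\mu_j)$ follow. In $\partial_iS_j$, the first term of $S_j$ and the term $l=i$ contribute $O(\ga_i/(1+|i-j|))$. The others contribute at most a constant times
\[
\sum_{l\ne j}\frac{\ga_l}{|l^2-j^2|}\,\frac{\ga_i}{1+|i-l|}\lesssim\frac{\ga_i}{1+|i-j|},
\]
because $1+|i-j|\le(1+|i-l|)(1+|l-j|)$.
\end{proof}

\subsection{The step-by-step sum rule}

In this subsection constants may depend on $c$. Let $H^x$ be the operator on $\R$ with potential $U_{\phi(x)}(\cdot-x)$ on $(-\infty,x)$ and $V$ on $(x,\infty)$. Put
\[
m=m(x,z)=\psi'(x,z)/\psi(x,z),\qquad m^\pm=m^\pm_{\phi(x)}(z),\qquad U=U(\phi(x)).
\]
Define $\K_x$, $\Nc_x$ and $Q(x)$ as before, using $m$, $m^+$ and $H^x$. By the definition of the tracking path, $c_j$ is an eigenvalue of $H^x$ either for all $x$ or for none.

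\begin{prop}\label{step}
Suppose that no $c_j$ is an eigenvalue of $H$, and that $Q(0)$ or $Q(X)$ is finite. Then
\[
Q(0)=Q(X)+\int_0^XW^2 .
\]
\end{prop}

\begin{proof}
The hypothesis implies, for all $x\in[0,X]$, that $\im m>0$ almost everywhere on $E$ and that $m$ is meromorphic across $\R\setminus E$. It also implies that the $H^x$ are uniformly bounded below.

For a function $f$ on $\T$, write $\dot f=\sum_j(\phi_j'-\Omega_j)\partial_jf$. For fixed $z\in\C_+$ we have $|\partial_jm^\pm|\le C(z)\ga_j$. So \eqref{A} and Lemma \ref{track} justify the chain rule, which gives
\begin{equation}\label{ric}
m'=V-z-m^2,\qquad (m^\pm)'=U-z-(m^\pm)^2+\dot m^\pm .
\end{equation}
We shall apply Cauchy's theorem to $Dh$, where
\[
D(z)=\int_0^XL\,dx,\qquad L=(W-\dot m^-)\Big(\frac1{m-m^-}-\frac1{m^+-m^-}\Big).
\]

\noindent\textbf{Growth in the upper half-plane.}
Put
\[
p=\frac1{m+i},\quad p^+=\frac1{m^++i},\quad g=\frac1{m^--i},\quad Z=(m-m^-)pg,\quad Z^+=(m^+-m^-)p^+g .
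\]
The functions $p,p^+,g$ are bounded by $1$, and
\begin{equation}\label{Z}
-2iZ=1-\frac{m-i}{m+i}\cdot\frac{m^-+i}{m^--i}
\end{equation}
has positive real part. From \eqref{ric} we find $L=(\log Z)'+K$, where
\begin{align}
K&=(V-z+1)p+(U-z+1+\dot m^-)g-\frac{W-\dot m^-}{m^+-m^-}\label{K}\\
&=(V-z+1)p+(U-z+1)g-\frac{\dot g\,(1-2ip^+)+Wp^+g}{Z^+}.\notag
\end{align}
Let $h^\circ=k\prod_j(1-e^{2i\alpha_j(z)})$, so that $|h^\circ|\lesssim|k|$. We claim that
\begin{equation}\label{Kb}
|Kh^\circ|\lesssim(1+|V(x)|)(1+|z|)^2\qquad\text{on }\C_+ .
\end{equation}
Outside the sets $N_j$ this follows from $|m^+-m^-|\asymp|k|$, $|m^\pm|\lesssim1+|k|$ and $|\dot m^-|\lesssim(1+|k|)|W|$.

In $N_j$ use \eqref{loc}, with $\beta=(\phi_j+\alpha)/2$. Then $g=\sin\beta/A$, where $A=r_j\cos\beta+(S_j-i)\sin\beta$. Since $|m^--i|^2\ge1+|m^-|^2$, we have $|A|^2\gtrsim|\sin\beta|^2+|\cos\beta|^2$. Hence $|\dot g|\lesssim j|W|$. Formula \eqref{loc} also writes $1/Z^+$ as a product of two factors of size $O(je^{\im\alpha/2})$, divided by $r_j\sin\alpha$. So $|1-e^{2i\alpha}|/|Z^+|\lesssim j$. This proves \eqref{Kb}.

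We now have
\begin{equation}\label{Dform}
D=\big[\log(-2iZ)\big]_0^X+\int_0^XK\,dx ,
\end{equation}
and the logarithms have bounded imaginary parts. Therefore $Dh^\circ/(z+i)^4$ belongs to the Hardy space $H^1(\C_+)$.

\smallskip\noindent\textbf{The points $c_j$.}
We can write $L=(Wg^2+\dot g)(p-p^+)/(ZZ^+)$. Neither $Z$ nor $Z^+$ vanishes at $z=c_j$, so $D$ is analytic near $c_j$. At $z=c_j$, the function $m^-$ is the logarithmic derivative of $u_j$. Comparing its Riccati equation with \eqref{ric} gives $Wg^2+\dot g=0$. Thus $D(c_j)=0$.

\smallskip\noindent\textbf{Boundary values on $E$.}
Here $m^\pm=q\pm iR$ with $q$ and $R$ real. By \eqref{ric},
\begin{gather*}
(\log\im m)'=-2\re m,\qquad(\log R)'=-2q+\dot R/R,\\
(\log|m-m^-|)'=\re\frac{W-\dot m^-}{m-m^-}-\re m-q,\qquad \re\frac{W-\dot m^-}{m^+-m^-}=\frac{\dot R}{2R}.
\end{gather*}
Since $\K_x=\log\big(|m-m^-|^2/(4R\im m)\big)$, these identities give $\re L=\frac12\partial_x\K_x$. Hence
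\begin{equation}\label{onE}
\re(Dh)=-\tfrac12(\K_0-\K_X)\,h\qquad\text{almost everywhere on }E.
\end{equation}

\noindent\textbf{Boundary values off $E$.}
On a component of $\R\setminus E$, write $m=\cot a$ and $m^-=\cot b$, with $a$ and $b$ continuous in $(x,\la)$. Put $\tau=b-a$. Then $\tau$ is strictly increasing in $\la$, and the eigenvalues of $H^x$ are the points where $\tau\in\pi\Z$. By \eqref{ric},
\[
a'=1-(V-\la+1)\sin^2a,\qquad b'=1-(U-\la+1+\dot m^-)\sin^2b .
\]
So \eqref{K} gives $\im K=-\tau'$. By \eqref{Z} we have $-2iZ=1-e^{2i\tau}$, whose argument is $\tau-\pi\lfloor\tau/\pi\rfloor-\pi/2$. Thus \eqref{Dform} yields
\[
\im D=-\pi\big[\lfloor\tau/\pi\rfloor\big]_0^X .
\]
The integer $\lfloor\tau/\pi\rfloor$ does not depend on $x$ when $\la=c_j$, or when $\la$ is very negative. Moreover, $\im h$ has the sign of $\la-c_j$ in $(a_j,b_j)$, and it is positive for $\la<0$. Therefore
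\begin{equation}\label{offE}
\re(Dh)=-\pi(\Nc_0-\Nc_X)\,|h|\qquad\text{almost everywhere on }\R\setminus E .
\end{equation}

\noindent\textbf{Asymptotics.}
Let $z\to\infty$ in the sector $\pi/4\le\arg z\le3\pi/4$. Then $m(x,z)=ik+o(1)$, uniformly for $x$ in compact sets \cite{At,CG}. From \eqref{mpm} we get $m^\pm=\pm ik+o(1)$ and $\dot m^\pm=O(|W|/|k|)$. The difference $y=m-m^+$ solves
\[
y'=W-\dot m^+-(m+m^+)y .
\]
Integrate this equation backward from $X+1$. The kernel is $e^{2ik(t-x)}(1+o(1))$ for $t>x$, and $-2ike^{2ikt}1_{t>0}$ is an approximate identity. So $2iky\to W$ in $L^2(0,X)$. Consequently
\begin{equation}\label{asy}
D(z)h(z)=\frac{1}{8iz}\Big(\int_0^XW^2+o(1)\Big).
\end{equation}

\noindent\textbf{Contour integration.}
Let $\chi_t(z)=(1+z^2/t^2)^{-2}$ with $t>1$. To have only finitely many real poles, replace $h$ by
\[
h_J=h^\circ\prod_{j\le J}\nu_j,\qquad
\nu_j=\frac{s_j}{(z-c_j)(1-e^{2i\alpha_j})}=-\frac{\ga_je^{-i\alpha_j}}{4(z-c_j)} .
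\]
The factor $\nu_j$ is bounded where $|z-c_j|\ge\ga_j/8$, and it equals $1+O(\ga_j/|z-c_j|)$. Since $D(c_j)=0$, the function $Dh_J/(z+i)^4$ is in $H^1(\C_+)$. Therefore
\[
\int_\R Dh_J\chi_t\,d\la=2\pi i\operatorname{Res}_{it}(Dh_J\chi_t).
\]
Take real parts and let $J\to\infty$. Outside the gaps with $j\le J$ we have $|h_J|\lesssim|h^\circ|$. So dominated convergence applies on $E\cup(-\infty,0)$, and the contribution of the gaps with $j>J$ tends to zero. On the gaps with $j\le J$, the ratio $h_J/h$ is positive and tends to $1$ uniformly.

Let $Q_t(x)$ be $Q(x)$ with the factor $\chi_t$ inserted in both integrals. One of $Q_t(0)$ and $Q_t(X)$ is finite. So \eqref{onE} and \eqref{offE} show that both are finite, and that
\[
-\frac\pi8\big(Q_t(0)-Q_t(X)\big)=\re\big(2\pi i\operatorname{Res}_{it}(Dh\chi_t)\big).
\]
Compute the residue on the circle $|z-it|=t/2$, using \eqref{asy} and $\operatorname{Res}_{it}(\chi_t/z)=-\frac12$. The right side tends to $-\frac\pi8\int_0^XW^2$ as $t\to\infty$. Since $\chi_t$ increases to $1$ on $\R$, the proposition follows.
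\end{proof}

\subsection{Passage to the limit: proof of Theorem \ref{sum}}

Suppose that no $c_j$ is an eigenvalue of $H$ and that $Q<\infty$. Proposition \ref{step} gives $\int_0^XW^2\le Q$ for every $X$. It remains to show that $Q\le\int_0^\infty W^2$ in all cases.

Let $V^X$ equal $V$ on $[0,X]$ and $U_{\phi(X)}(\cdot-X)$ on $(X,\infty)$. Its tracking path agrees with $\phi$ on $[0,X]$. For this potential the operator $H^X$ is periodic, so $Q(X)=0$ and no $c_j$ is an eigenvalue. By Proposition \ref{step}, the functional of $V^X$ equals $\int_0^XW^2$.

Let $X\to\infty$. The whole-line operators converge to $H$ in the strong resolvent sense. So $\Nc(\la)$ is at most the lower limit of the corresponding ranks, and Fatou's lemma handles the second term of $Q$.

For the first term, note that
\[
\K=-\log(1-|\rho|^2),\qquad\rho=\frac{m-m^+_{\ph^\circ}}{m-m^-_{\ph^\circ}} .
\]
Near a compact interval in the interior of $E$, the functions $\rho$ attached to $V^X$ are uniformly bounded in $\C_+$. They converge pointwise to the function attached to $V$. Their boundary values therefore converge weakly in $L^2$ on that interval. The integrand is convex and lower semicontinuous in $\rho$, so the integral is weakly lower semicontinuous. Exhausting $E$ gives $Q\le\int_0^\infty W^2$. \qed

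\subsection{Proof of Corollary \ref{cor2}}

Put $w_n=\int_n^{n+1}w$. All $U_\ph$ have the same mean, so $\bar v_n=w_n$ for every choice of $\ph^n$. For fixed $j$ let $y_n=\min(w_n,\ga_j)$. By monotonicity, \eqref{orl} is equivalent to $\sum_j\sum_ny_n^2<\infty$.

Assume \eqref{orl}. Let $n_j$ be the number of $n$ with $w_n>\ga_j$, and set
\[
\ph_j^n=\ph_j^\circ+\frac1{\pi j}\sum_{n\le l<n_j}w_l .
\]
The $j$th drift term in \eqref{P} vanishes for $n<n_j$ and is at most $w_n^2$ for $n\ge n_j$. By Lemma \ref{coord}(c), $\sum_n\|U_{\ph^n}-V_0\|^2\lesssim\sum_jn_j\ga_j^2$. So (P) holds.

Conversely, assume (P). Fix $j$, and lift the $\ph_j^n$ to $\R$ so that
\[
\epsilon_n=\pi j(\ph_j^{n+1}-\ph_j^n)+w_n
\]
has least modulus. Put $f_n=\ga_j|\cos\ph_j^n-\cos\ph^\circ_j|$. By \eqref{P} and \eqref{mulip}, $\sum_j\sum_n(\epsilon_n^2+f_n^2)<\infty$.

Choose a $2\pi$-periodic function $G$, bounded in $C^2$ uniformly in $j$, with $G'=1$ within distance $1/2$ of $\pm\ph^\circ_j$. Then $|1-G'(\ph_j^n)|\lesssim f_n/\ga_j$. The sequence $\zeta_n=y_n^2/w_n$ (taken to be $0$ if $w_n=0$) satisfies $\zeta_n\le y_n$. It first increases and then decreases, so its total variation is at most $2\ga_j$.

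Multiply the definition of $\epsilon_n$ by $\zeta_nG'(\ph_j^n)$ and sum over $n$. Use
\[
G'(\ph_j^n)(\ph_j^{n+1}-\ph_j^n)=G(\ph_j^{n+1})-G(\ph_j^n)+O\big((\epsilon_n^2+w_n^2)/j^2\big)
\]
and sum by parts. This gives
\[
\sum_ny_n^2\lesssim j\ga_j+\sum_ny_n(|\epsilon_n|+f_n)+\frac1j\sum_n(\ga_j\epsilon_n^2+w_0y_n^2).
\]
The left side is finite, because $w\in L^2$. For large $j$ we can therefore absorb the terms containing $y_n$, and we obtain $\sum_ny_n^2\lesssim j\ga_j+\sum_n(\epsilon_n^2+f_n^2)$. This is summable over $j$. \qed

\subsection{Proof of Corollary \ref{cor1}}

Under \eqref{P}, the sequence $d_\infty(\ph^{n+1},\ph^n)$ is square summable. Lemma \ref{coord}(c) then gives \eqref{D}.

Suppose that $\J$ is finite and \eqref{D} holds, and let $\ph^n$ attain the infimum in \eqref{D}. Both $\|v_n\|$ and $\|U_{\ph^{n+1}}-U_{\ph^n}\|$ are square summable. The monodromy matrix at $c_j$ is Lipschitz in the potential and has fixed distinct eigenvalues. So its eigendirection $\Theta_j^-$ is Lipschitz in the potential as well. By Lemma \ref{coord}(b), $d_\infty(\ph^{n+1},\ph^n)$ is square summable. As $\J$ is finite, this gives (P).

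If $\J$ is infinite, then $t^{-2}\sum_j\min(t,\ga_j)^2\to\infty$ as $t\to0$. So there is a nonincreasing step function $w\in L^2$ that violates \eqref{orl}. The potential $V_0+w$ satisfies \eqref{D} but not (S). \qed

\section{Appendix 1: proofs of Lemmas \ref{coord} and \ref{track}}

In this appendix $\Delta$ denotes the difference of a quantity at two points $\ph$ and $\tilde\ph$.

\subsection{Lemma \ref{coord}(a) and (c)}

Let $\alpha=\alpha_j(c_j)\in[\pi/3,2\pi/3]$ and $\beta=(\ph_j\mp\alpha)/2$. By \eqref{loc}, $\Theta_j^\pm$ is the polar angle of the vector
\[
\Big(\frac{r_j}{\pi j}\cos\beta+\frac{S_j}{\pi j}\sin\beta,\ \sin\beta\Big).
\]
By Lemma \ref{est}, the pair $(r_j,S_j)/(\pi j)$ stays in a compact subset of $(0,\infty)\times\R$ and equals $(1,0)+O(j^{-2})$. Hence $\Theta^\pm_j=\beta+e_j^\pm(\ph)$, where $e_j^\pm$ is a continuous real function on $\T$ with
\begin{equation}\label{ej}
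|\Delta e_j^\pm|\lesssim\frac{|\Delta\ph_j|}{j^2}+\frac1j\sum_i\frac{\ga_i|\Delta\ph_i|}{1+|i-j|}.
\end{equation}
With \eqref{sums}, this gives the first claim of (a). The second holds because the two values of $\beta$ differ by $\alpha$. The third follows from $|d\alpha/dc_j|\lesssim1/\ga_j$ and Cauchy's estimates for $r_j$ and $S_j$.

For (c), put $d=d_2(\ph,\tilde\ph)$, choose lifts with $|\Delta\ph_j|\le\pi$, and run the flow \eqref{dub} from both points. By Lemma \ref{est} and the Cauchy--Schwarz inequality,
\[
|\Delta\Omega_j|\lesssim\Big(\sum_i\ga_i^2|\Delta\ph_i(x)|^2\Big)^{1/2}.
\]
Gronwall's inequality gives $\Delta\ph_j(x)=\Delta\ph_j+O(d)$ on $[0,1]$. Also $\ph_j(x)=\ph_j+2\pi jx+O(1/j)$. Therefore
\[
U_\ph(x)-U_{\tilde\ph}(x)=\re\sum_j\ga_j(e^{i\ph_j}-e^{i\tilde\ph_j})e^{2\pi ijx}+O(d),
\]
and Parseval's identity proves (c).

\subsection{Lemma \ref{coord}(b)}

\noindent\textbf{Surjectivity.}
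Given real numbers $\theta_j$, consider the map
\[
\ph\mapsto\big(2\theta_j-\alpha_j(c_j)-2e_j^-(\ph)\big)_j .
\]
It sends $\R^\J$ continuously into a product of compact intervals. By the Schauder--Tychonoff theorem it has a fixed point, which solves $\Theta^-(\ph)=\theta$.

\smallskip\noindent\textbf{Injectivity.}
Suppose that $\Theta^-(\ph)=\Theta^-(\tilde\ph)$. The function
\[
Y=\Delta m^+\,\Delta m^-=(\Delta q)^2+(\Delta R)^2
\]
is meromorphic in $\C$, with poles only at the points $\mu_j$ and $\tilde\mu_j$. It equals $|\Delta m^+|^2$ on $E$. On the circles $|z|=\pi^2(N+\frac12)^2$ it is $O(N^{-2})$, by the estimates that gave \eqref{sums}.

In $N_j$ we have $Y_j:=(z-\mu_j)(z-\tilde\mu_j)Y=\ga_j^2B(\alpha)B(-\alpha)$, where
\[
B(\alpha)=\Delta m^-\,\sin\frac{\ph_j+\alpha}2\,\sin\frac{\tilde\ph_j+\alpha}2 .
\]
By \eqref{loc}, $B$ is analytic and $2\pi$-periodic. So $Y_j$ is analytic in $z\in N_j$. It vanishes at $c_j$, because the angles $\Theta_j^-$ agree.

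Assume $Y\not\equiv0$. The real function $Y_j$ is positive just outside both ends of $[a_j,b_j]$. So it has an even number of zeros in this interval, counted with multiplicity, and hence a second zero $\tilde c_j$. Then
\[
Y(z)\prod_j\frac{(z-\mu_j)(z-\tilde\mu_j)}{(z-c_j)(z-\tilde c_j)}
\]
is entire and tends to zero on the circles above. It must vanish, a contradiction. Hence $\Delta m^+=0$. By \eqref{loc}, $m_\ph^+$ has a pole at $\alpha=\ph_j$ and at no other real $\alpha$ modulo $2\pi$. So $\ph=\tilde\ph$. As $\T$ is compact, $\Theta^-$ is a homeomorphism.

The same argument shows that the differential is injective. Let $u$ be a bounded real sequence with $\partial_u\Theta_j^-(\ph)=0$ for all $j$. Replace $\Delta$ by $\partial_u$ and $\tilde\ph$ by $\ph$ throughout. We obtain $\partial_um^+=0$, and the coefficient of the double pole at $\alpha=\ph_j$ gives $u_j=0$.

\smallskip\noindent\textbf{The Lipschitz bounds.}
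Take lifts with $|\Delta\ph_j|\le\pi$, and put $d=d_2(\ph,\tilde\ph)$. By \eqref{ej}, there is $j_0$ such that
\begin{equation}\label{tail}
|\Delta\ph_j|\lesssim|\Delta\Theta_j^-|_\pi+d/j\qquad(j>j_0).
\end{equation}
Suppose that the bound for $p=2$ fails. Then there is a sequence of pairs with $d>0$ and $d_2(\Theta^-(\ph),\Theta^-(\tilde\ph))=o(d)$. By \eqref{tail}, the unit vectors $(\ga_j\Delta\ph_j/d)_j$ form a precompact subset of $\ell^2$. Along a subsequence they converge to a unit vector $(\ga_ju_j)_j$ with $u$ bounded, and the pairs converge in $\T\times\T$.

If the two limit points differ, they contradict injectivity. If they coincide, divide $\Delta\Theta_j^-$ by $d$ and pass to the limit. This is justified by the bound $|\partial_i\Theta_j^-|\lesssim\ga_i/|i-j|$ for $i\ne j$. We get $\partial_u\Theta_j^-=0$ for all $j$, which contradicts injectivity of the differential.

The bound for $p=\infty$ follows from the bound for $p=2$. Use \eqref{tail} for $j>j_0$, and $|\Delta\ph_j|\le d/\ga_j$ for $j\le j_0$. \qed

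\subsection{Lemma \ref{track}}

For a solution $u$ at energy $z$, the vector $\mathbf u=(u'/\pi j,\,u)$ satisfies
\begin{equation}\label{sys}
\mathbf u'=\pi j\begin{pmatrix}0&-1\\1&0\end{pmatrix}\mathbf u+\frac{V-z+\pi^2j^2}{\pi j}\begin{pmatrix}0&1\\0&0\end{pmatrix}\mathbf u .
\end{equation}
For $z=c_j$ its polar angle solves
\[
\theta'=\pi j+\frac{c_j-\pi^2j^2-V}{\pi j}\sin^2\theta .
\]
Fix $x$. Let $\ph(t)$ be the Dubrovin flow from $\phi(x)$, and put $v=V(x+\cdot)-U_{\phi(x)}$. The angle $\Theta_j^-(\ph(t))$ solves the same equation with potential $U_{\phi(x)}$. Gronwall's inequality and Lemma \ref{coord}(b) give
\begin{equation}\label{comp}
d_\infty(\phi(x+t),\ph(t))\lesssim_c\int_0^t|v|\qquad(0\le t\le1).
\end{equation}
So each $\phi_j$ is locally absolutely continuous. Letting $t\to0$ at a Lebesgue point of $V$ gives $|\phi_j'-\Omega_j|\lesssim_c|W|$. The estimate \eqref{comp} also gives $|W(x+t)-v(t)|\lesssim_c\int_0^t|v|$. By Gronwall's inequality, $\|W(x+\cdot)\|\asymp_c\|v\|$.

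Let $T(V)$ be the transfer matrix of \eqref{sys} over $[0,1]$ at $z=c_j$. Let $\Rot(t)$ be the rotation by the angle $t$, and let $\hat v(j)=\int_0^1ve^{-2\pi ijx}dx$. For $\|v\|\le M$ we claim that
\begin{equation}\label{mono}
T(U_\ph+v)=\Rot\Big(-\frac{\bar v}{2\pi j}\Big)T(U_\ph)+O_M\Big(\frac{|\hat v(j)|}{j}+\frac{\|v\|}{j^2}\Big).
\end{equation}
To see this, factor out $\Rot(\pi jx)$ in \eqref{sys} and expand in powers of the second term. The second matrix in \eqref{sys} becomes $-\frac12$ times the first, plus constant matrices multiplied by $\cos2\pi jx$ and $\sin2\pi jx$. This identifies the first-order term. The higher-order terms for the two potentials differ by $O_M(\|v\|/j^2)$, and $(-1)^jT(U_\ph)=I+O(1/j)$. This proves \eqref{mono}.

The matrix $T(U_\ph)$ preserves the direction $\Theta_j^-(\ph)$. Taking $\ph=\phi(n)$, we obtain
\[
\Big|\theta_j(n+1)-\theta_j(n)+\frac{\bar v}{2\pi j}\Big|_\pi\lesssim_M\frac{|\hat v(j)|}j+\frac{\|v\|}{j^2}.
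\]
The last claim of the lemma now follows from Lemma \ref{coord}(a), from \eqref{comp} with $t=1$, and from Bessel's inequality. \qed

\section{Appendix 2: proof of Proposition \ref{aver}}

In this appendix constants may depend on $\sup_n\|v_n\|$, but not on $j$ or $c_j$.

\subsection{Reduction to one gap}

Lift the $\ph_j^n$ to $\R$ so that $\epsilon_{j,n}=j(\ph_j^{n+1}-\ph_j^n)+\bar v_n/\pi$ has least modulus. Put
\[
t_n=\|v_n\|+\Big(\sum_j\epsilon_{j,n}^2\Big)^{1/2},\qquad
\sigma_{j,n}=\frac{|\hat v_n(j)|+|\epsilon_{j,n}|}j+\frac{t_n}{j^2}.
\]
By \eqref{P} and Bessel's inequality, $\sum_jj^2\sum_n\sigma_{j,n}^2<\infty$. Now fix $j$, write $\sigma_n=\sigma_{j,n}$, and put $\delta_n=|\theta_j(n)-\Theta^-_j(\ph^n)|_\pi$. By \eqref{lyap} there is an integer $\ell\asymp j/\ga_j$ such that $1\le\ell\Lambda(c_j)\lesssim1$ for all $c_j\in I_j$. We shall prove
\begin{equation}\label{goal}
\mathbb E\sum_n\delta_n^2\lesssim\ell+\ell^2\sum_n\sigma_n^2 .
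\end{equation}
After multiplication by $\ga_j^2$, the right side is $O(j\ga_j+j^2\sum_n\sigma_n^2)$. This is summable over $j$, so \eqref{goal} implies the proposition.

Let $B_n$ be the matrix whose columns are the unit vectors with angles $\Theta_j^-(\ph^n)$ and $\Theta_j^+(\ph^n)$. By Lemma \ref{coord}(a), $B_n^{-1}$ is bounded and
\[
B_{n+1}=\Rot(-\bar v_n/2\pi j)\,B_n+O(\sigma_n).
\]
The columns of $B_n$ are the growing and the decaying eigenvector of $T(U_{\ph^n})$. By \eqref{mono}, the transfer matrix from $n$ to $n+1$, written in these frames, is
\begin{equation}\label{hyp}
(-1)^jB_{n+1}^{-1}T(V(n+\cdot))B_n=\begin{pmatrix}e^\Lambda&0\\0&e^{-\Lambda}\end{pmatrix}+O(\sigma_n).
\end{equation}

Cut the nonnegative integers into blocks of length $\ell$. Call a block \emph{good} if the sum of $\sigma_n$ over it is at most a small constant $\eta$, and \emph{bad} otherwise. This notion does not depend on $c_j$. By the Cauchy--Schwarz inequality, the number of bad blocks is $O(\ell\sum_n\sigma_n^2)$. Each of them contributes $O(\ell)$ to $\sum\delta_n^2$. The number of maximal runs of good blocks exceeds the number of bad blocks by at most one. So it suffices to show, for every finite run of good blocks covering $n_0\le n<n_1$, that
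\begin{equation}\label{run}
\mathbb E\sum_{n_0\le n<n_1}\delta_n^2\lesssim\ell+\ell^2\sum_{n_0\le n<n_1}\sigma_n^2 .
\end{equation}
An infinite run is then handled by monotone convergence.

\subsection{A run of good blocks}

Use coordinates $(\xi_1,\xi_2)$ in the frames $B_n$. The product of the matrices \eqref{hyp} over part of a good block is the corresponding diagonal matrix plus $O(\eta)$. So for small $\eta$, the product over a whole good block maps the cone $|\xi_2|\le|\xi_1|$ into itself and at least doubles $|\xi_1|$ there. Its inverse has the same properties with the two coordinates exchanged.

Let $\mathbf f$ be the solution with coordinates $(1,0)$ at $n_0$. Then $|\mathbf f(n)|\gtrsim2^{(n-n_0)/\ell}$. Its slope $\varrho_n=\xi_2/\xi_1$ is bounded, and it satisfies $\varrho_{n+1}=e^{-2\Lambda}\varrho_n+O(\sigma_n)$. By Young's inequality,
\begin{equation}\label{slope}
\sum_{n_0\le n<n_1}\varrho_n^2\lesssim\ell^2\sum_{n_0\le n<n_1}\sigma_n^2 .
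\end{equation}

Let $y$ be a solution whose direction at $n_1$ is the value of $\Theta_j^+(\ph^{n_1})$ for the energy $o_j$. This boundary condition does not depend on $c_j$. By Lemma \ref{coord}(a), we can fix $\varepsilon_0$, depending only on $E$, so that this direction lies in the cone $|\xi_1|\le|\xi_2|$ for all $c_j\in I_j$. Then $\mathbf y(n_0)$ lies in this cone too, and
\[
|\mathbf y(n)|\lesssim2^{-(n-n_0)/\ell}|\mathbf y(n_0)| .
\]

Let $\tau=\tau(c_j)$ be the angle between $\mathbf u_j(n_0)$ and $\mathbf y(n_0)$. Expand $\mathbf u_j$ in the basis $\mathbf f,\mathbf y$, with all three vectors of length one at $n_0$. The first coefficient has modulus $\gtrsim|\sin\tau|$, and the second is bounded. Hence
\[
\delta_n\lesssim|\varrho_n|+\min\Big(1,\frac{4^{-(n-n_0)/\ell}}{|\sin\tau|}\Big).
\]
The squares of the last term sum to $O(\ell(1+\log(1/|\sin\tau|)))$. In view of \eqref{slope}, the bound \eqref{run} will follow from
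\begin{equation}\label{logb}
\mathbb E\log\frac1{|\sin\tau|}\lesssim1 .
\end{equation}

\subsection{Averaging over the energy}

For $z\in\C_+$, let $y$ be the solution with the same real boundary condition at $n_1$. Let $u$ be the solution for $H$ that is square integrable at $-\infty$. The functions $M_y=y'/(\pi jy)$ and $M_u=u'/(\pi ju)$, evaluated at $n_0$, satisfy $\im M_y>0>\im M_u$. So
\[
\Phi(z)=\frac{M_y-i}{M_y+i}\cdot\frac{M_u+i}{M_u-i}
\]
maps $\C_+$ into the unit disc. On $I_j$ we have $|1-\Phi|=2|\sin\tau|$.

Put $z_0=o_j+i\ga_j$. At the energy $o_j$, the transfer matrices within the first block of the run are bounded, by \eqref{hyp}. Moving to $z_0$ changes the coefficients in \eqref{sys} by $O(\ga_j/j)$, on an interval of length $\ell\asymp j/\ga_j$. So the transfer matrices remain bounded. They have determinant one, and therefore $|\mathbf y(x)|\asymp|\mathbf y(n_0)|$ on $[n_0,n_0+\ell]$.

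On each unit interval of this block we have $\int|y|^2\gtrsim|\mathbf y(n_0)|^2$. Indeed, test the equation against $\bar y$ times the square of a cutoff function. This gives
\[
j^2|\mathbf y(n_0)|^2\lesssim j^2\int|y|^2+|\mathbf y(n_0)|\Big(\int|y|^2\Big)^{1/2}.
\]
Since $\im(\bar yy')(n_0)=\ga_j\int_{n_0}^{n_1}|y|^2$, we conclude that
\[
1-|\Phi(z_0)|^2\ge\frac{2\im M_y}{1+|M_y|^2}=\frac{2\ga_j}{\pi j\,|\mathbf y(n_0)|^2}\int_{n_0}^{n_1}|y|^2\gtrsim\frac{\ga_j\ell}{j}\gtrsim1 .
\]
Thus the nonnegative harmonic function $\log(2/|1-\Phi|)$ is $O(1)$ at $z_0$. Its value there dominates the Poisson integral of its boundary values. The Poisson kernel at $z_0$ is $\gtrsim1/|I_j|$ on $I_j$. This proves \eqref{logb}, and with it Proposition \ref{aver}. \qed

\end{document}
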